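\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\title{Birational types of moduli of vector bundles on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\hcf}{hcf}
\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\moduli}[2]{\mathfrak{M}_{#1,#2}}
\newcommand{\PGL}[1]{PGL_{#1}}
\newcommand{\ramto}{\dashrightarrow}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
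\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sV}{\mathsf{V}}
\begin{document}
\maketitle

\section{Introduction}\label{sec:intro}

Fix a smooth projective complex curve $C$ of genus $g\geq2$. The stable
bundles on $C$ of rank $r$ and degree $d$ have a moduli space
$\moduli{r}{d}$ of dimension $r^2(g-1)+1$, and those with a given
determinant $L$ of degree $d$ form a subvariety $\moduli{r}{L}$ of
dimension $(r^2-1)(g-1)$. Writing $h=\hcf(r,d)$, King and Schofield
\cite{KS} (see also \cite{Hof}) found birational equivalences
\begin{equation}\label{eq:KS}
\moduli{r}{d}\sim\moduli{h}{0}\times\Aff^{(r^2-h^2)(g-1)},\qquad
\moduli{r}{L}\sim\moduli{h}{\cO}\times\Aff^{(r^2-h^2)(g-1)}.
\end{equation}

We ask whether this reduction is the last one: can two values of $h$
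give the same birational type, and can more affine factors be split
off? We call $C$ \emph{very general} if its moduli point lies on no
proper closed subvariety defined over $\overline{\mathbb Q}$.
For such curves of large genus, the first question has a complete answer.

\begin{theorem}\label{thm:1}
Let $h=\hcf(r,d)$ and $h'=\hcf(r',d')$, and let $C$ be very general of
genus $g\geq\max(h,h')^5$. Then $\moduli{r}{d}$ and $\moduli{r'}{d'}$
are stably birational if and only if $h=h'$, and birational if and only
if $h=h'$ and $r=r'$. The same holds for the spaces with fixed determinant.
\end{theorem}

For the second question, let $\sdim X$ be the least dimension of a
variety stably birational to $X$. For a prime power $a=p^m>1$, put
\[
g_0(a)=\begin{cases}
3(p^2+p+1)&\text{if }m=1,\\
(pa^2-1)(pa^2-p)/(2p-2)&\text{if }m>1.
\end{cases}
\]
In both cases $g_0(a)\leq a^5$.

\begin{theorem}\label{thm:2}
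Let $a=p^m>1$ be the largest power of the prime $p$ dividing $h$, and let
$C$ be very general of genus $g\geq g_0(a)$. Then
\[
\sdim\moduli{r}{L}\geq(a^2-1)(g+1-2m),\qquad
\sdim\moduli{r}{d}\geq g+(a^2-1)(g+1-2m).
\]
In particular, if $h=p$ is prime and $g\geq3(p^2+p+1)$, then
$\moduli{h}{0}$ and $\moduli{h}{\cO}$ have the least dimension in their
stable birational classes. They are not ruled, and the affine factors in
\eqref{eq:KS} are as large as possible.
\end{theorem}

Thus $\moduli{2}{\cO}$, although unirational, is not ruled for a very
general curve of genus at least $21$. When $h$ has several prime factors,
a further stable reduction does exist, on every curve.

\begin{theorem}\label{thm:3}
If $h=a_1\cdots a_l$ with the $a_i$ pairwise coprime, then
\[
\sdim\moduli{r}{L}\leq g(h-1)+\sum_i(a_i-1)(gh-a_i-1).
\]
Consequently $\sdim\moduli{h}{\cO}<\dim\moduli{h}{\cO}$ whenever $h>1$ is
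not a prime power and $(g,h)\neq(2,6)$.
\end{theorem}

Two things are left open. We prove no lower bound in small genus, for
instance in rank $2$ and genus $3$. Also, for $h=p^m$ with $m>1$, our lower
bound falls short of $\dim\moduli{h}{\cO}$ by $(2m-2)(h^2-1)$, a quantity
independent of $g$.

The Brauer group cannot separate these spaces, since it vanishes on a
desingularisation of the compactified space with fixed determinant
\cite{BHH}. We use instead an invariant $e(X)\leq\sdim X$, in the spirit of
essential dimension, which measures how far a generic point of $X$ over a
large $p$-adic field can be simplified by moving it along a rational
curve. To bound it, we find a generic bundle whose Brauer class is a
division algebra with purely inseparable residue field, and show that
most of its moduli stay constant modulo the maximal ideal along every such
curve. The idea of proving non-ruledness through inseparability in
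characteristic $p$ is due to Koll\'ar \cite{Kol95}, and our treatment of
rational curves is a form of the specialisation of $R$-equivalence
\cite{Kol04}. Theorem~\ref{thm:3} is modelled on the reduction of matrix
invariants of composite size \cite{Kat,Sch}.

Section~\ref{sec:coprime} proves Theorem~\ref{thm:3}, defines $e(X)$ and
reduces its calculation to ranks which are powers of $p$. In
Section~\ref{sec:curve}, we choose a $p$-adic curve for which the logarithm
of the Jacobian has a simple leading term. In Section~\ref{sec:matrix}, we
use this to write the determinant condition in matrix coordinates and to
construct the generic bundle. The last section proves that this bundle is
rigid and deduces Theorems~\ref{thm:1} and~\ref{thm:2}.

\section{Reduction to prime powers}\label{sec:coprime}

Here we separate the contributions of the primes dividing $h$. The base
field $k$ is algebraically closed of characteristic $0$, and quotients are
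understood birationally. We start from the description of bundles by
points of projective space attached to a divisor, as in \cite{BB}.

Let $D_0$ be a general effective divisor of degree $gh$. Let $k_1$ be the
function field of $|D_0|$, and let $k_2$ be the \'etale $k_1$-algebra of
degree $gh$ given by its generic member. For $c$ dividing $h$, put
\[
X_c=R_{k_2/k_1}\PP^{c-1},\qquad Y_c=X_c/\PGL{c},
\]
where $R$ denotes Weil restriction. The action is generically free since
$gh>c$. Products of these varieties are taken over $k_1$, and the results
are regarded as varieties over $k$ through their function fields.

\begin{lemma}\label{lem:Y}
The variety $Y_c$ is stably birational to $\moduli{c}{\cO}$.
\end{lemma}

\begin{proof}
The variety $X_c$ parametrizes quotients $\cO^c\to\cO_D$ with $D\in|D_0|$
reduced. Dualising the kernel gives an inclusion $\cO^c\subset E$ with
$\det E\cong\cO(D_0)$. If we split $D_0$ into $c$ parts of degree
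$gh/c\geq g$, we get an example with $H^1(E)=0$. The inclusions with
$\det E\cong\cO(D_0)$ and $H^1(E)=0$ form an irreducible family, because
the stack of bundles with given determinant is irreducible. Hence $Y_c$ is
birational to the bundle of Grassmannians of $c$-planes in $H^0(E)$ over
$\moduli{c}{\cO(D_0)}\cong\moduli{c}{\cO}$. The Brauer class of this moduli
space is represented by an algebra of degree $c$. By
\cite[Lemma 5.2]{KS}, this implies that the generic fibre of the
Grassmannian bundle is rational.
\end{proof}

\begin{proposition}\label{prop:product}
If $h=a_1\cdots a_l$ with the $a_i$ pairwise coprime, then $Y_h$ is stably
birational to $Y_{a_1}\times\dots\times Y_{a_l}$.
\end{proposition}

\begin{proof}
Embed $G=\prod\PGL{a_i}$ in $\PGL{h}$ by the tensor product. The variety
$(X_h\times\prod X_{a_i})/G$ maps to $\prod Y_{a_i}$ and to $X_h/G$. Over
the function field of either base, the generic $G$-torsor gives central
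simple algebras $A_i$ of degree $a_i$. In the first case extension by $k_2$
splits every $A_i$, and in the second it splits $\bigotimes A_i$. These
conditions are equivalent, as the degrees are coprime. So both generic
fibres are products of Weil restrictions of split Severi--Brauer varieties,
and are rational.

It remains to consider $X_h/G\to Y_h$. Let $A$ be the algebra of degree $h$
over $k(Y_h)$, with primary decomposition $A=\bigotimes A_i$. The generic
fibre is $\PGL{1}(A)/G'$, where $G'=\prod\PGL{1}(A_i)$. Over any extension
field, two such decompositions of $A$ are conjugate, by the uniqueness of
the factors and the Skolem--Noether theorem. Thus the $G'$-torsor
$\PGL{1}(A)\to\PGL{1}(A)/G'$ has a rational section. Both $\PGL{1}(A)$ and
$G'$ are rational, so the quotient is stably rational.
\end{proof}

Now $|D_0|$ has dimension $g(h-1)$ and $Y_c$ has dimension
$(c-1)(gh-c-1)$ over $k_1$. With \eqref{eq:KS}, this proves the inequality
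in Theorem~\ref{thm:3}. For $l=2$, its right side is less than
$(h^2-1)(g-1)$ by
\[
(a_1-1)(a_2-1)\bigl(gh-(a_1+1)(a_2+1)\bigr).
\]
If $a_1,a_2>1$, this is positive unless $(g,h)=(2,6)$. So
Theorem~\ref{thm:3} is proved.

From now on we fix a prime $p$ and take $k=\CC_p$, with ring of integers
$\oo$ and maximal ideal $\mm$. A bar denotes reduction to the residue
field. Complete $k(t_1,t_2,\dots)$ for the Gauss norm, and let $F$ be the
completion of the maximal unramified extension of the result. Then
$|F^*|=|k^*|$ is divisible, and the residue field $\kappa$ of $F$ is the
separable closure of $\Fbar(t_1,t_2,\dots)$. As $F$ has no tame extensions,
all its finite extensions have $p$-power degree. In particular, a central
simple $F$-algebra of degree prime to $p$ is split.

\begin{definition}\label{def:e}
For an irreducible $k$-variety $X$, let $e(X)$ be the least integer $e$
with the following property. For every $k$-embedding $\eta\colon k(X)\to F$
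and every dense open $U\subset X$, there is a rational map
$f\colon\PP^1_F\ramto U$, defined at $0$ and $\infty$, such that
$f(0)=\eta$ and $f(\infty)$ lies over a point of $U$ whose residue field
has transcendence degree at most $e$ over $k$.
\end{definition}

\begin{lemma}\label{lem:e}
\begin{enumerate}
\item[(i)] If $X\ramto Y$ is dominant and every $k$-embedding $k(Y)\to F$
extends to $k(X)$, then $e(Y)\leq e(X)$.
\item[(ii)] $e(X)$ is a stable birational invariant, and $e(X)\leq\sdim X$.
\item[(iii)] If $a\geq1$ is the largest power of $p$ dividing $h$, then
$e(\moduli{h}{\cO})=e(\moduli{a}{\cO})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), compose the map $f$ for $X$ with $X\ramto Y$.

Clearly $e(X)$ is a birational invariant, and constant maps give
$e(X)\leq\dim X$. Since $F$ has infinite transcendence degree over $k$,
part (i) gives $e(X)\leq e(X\times\Aff^1)$. Conversely, given a generic
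point $(\eta,b)$ of an open set $U\subset X\times\Aff^1$, choose $f$ for
$\eta$ and the image of $U$ in $X$. There is $b'\in k$ with
$(f(\infty),b')\in U$, and we may use $t\mapsto(f(t),(b+b't)/(1+t))$. This
proves (ii).

For (iii), write $h=ab$ and consider
$Y_a\times X_b\to Y_a\times Y_b\to Y_a$. The composite has rational generic
fibre, so its source and target have the same invariant. Every
$\PGL{b}$-torsor over $F$ is trivial, so (i) applies to the first map. It
applies to the second because it applies to the composite. Hence
$e(Y_a\times Y_b)=e(Y_a)$. Now use Lemma~\ref{lem:Y} and
Proposition~\ref{prop:product}.
\end{proof}

\section{Formal groups and the choice of curve}\label{sec:curve}

Our next task is to find a curve whose Jacobian has a convenient formal
group. For the rest of the paper, $a=p^m>1$ and
\[
N=a^2,\qquad q=pN,\qquad n=\frac{q-1}{p-1}.
\]
Note that $n>N$, and that $g_0(a)$ is $3n$ if $m=1$ and $n(q-p)/2$ otherwise.

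Let $G$ be a commutative formal group over $\oo$. An \emph{arc} in $G$ is a
pointed map from the formal line, that is, a curve in the sense of Cartier;
see \cite{Zink}. The logarithm of an arc has the form
$\log\gamma(z)=\sum_{i\geq1}c_iz^i/i$ with $c_i\in\Lie G$, and for each
$l\geq1$ there is an arc $\sF_l\gamma$ with logarithm $\sum c_{li}z^i/i$.
Arcs $\gamma_j$ form a \emph{basis} if their tangent vectors $e_j$ are a
basis of $\Lie G$. Every arc is then of the form $\sum\gamma_j(f_j(z))$ with
$f_j\in z\oo[[z]]$.

\begin{definition}\label{def:frame}
A \emph{frame} for $G$ consists of a basis of arcs $\gamma_j$, non-zero
elements $\pi_j\in\mm$, a permutation $j\mapsto j'$ of the indices and
powers $q_j\geq p$ of $p$, such that
\begin{enumerate}
\item[(i)] every cycle of the permutation contains an index with $q_j>p$,
\item[(ii)] in the basis $\epsilon_j=\pi_je_j$, the series
$\log\gamma_j(\pi_js)$ has coefficients in $\oo$ and
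\[
\log\gamma_j(\pi_js)\equiv s\,\epsilon_j-s^{q_j}\epsilon_{j'}\pmod{\mm}.
\]
\end{enumerate}
An index is \emph{special} if $j'=j$ and $q_j=q$.
\end{definition}

Frames for two groups give a frame for their product. They can be obtained
from complex multiplication as follows. Put $W=W(\Fbar)\subset\oo$.

\begin{lemma}\label{lem:CM}
Let $G$ be a formal group over $W$ whose reduction has finite height and no
multiplicative part. Suppose that a finite abelian group $\Gamma$ of order
prime to $p$ acts on $G$, with distinct characters on the Dieudonn\'e module
of the reduction. Let $\Phi$ be the set of characters on $\Lie G$. Then
$G_\oo$ has a frame indexed by $\Phi$, in which $q_j$ is the least power
$p^\nu>1$ with $j^{p^\nu}\in\Phi$, and $j'=j^{q_j}$.
\end{lemma}

\begin{proof}
The $p$-typical arcs form a $\ZZ_p$-module. By averaging over $\Gamma$, we
can choose a basis of $p$-typical arcs with
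$\zeta\gamma_j(z)=\gamma_j(j(\zeta)z)$ for $\zeta\in\Gamma$. Write
$\sF=\sF_p$. Cartier's structure equations
$\sF\gamma_j=\sum_{\nu\geq1,\,i}\sV^{\nu-1}[c_{\nu ji}]\gamma_i$, with
$c_{\nu ji}\in W$, say that
\begin{equation}\label{eq:cartier}
\log\gamma_j(z)=ze_j+\frac1p\sum_{\nu,i}\log\gamma_i(c_{\nu ji}z^{p^\nu}).
\end{equation}
By their uniqueness, $c_{\nu ji}=0$ unless $i=j^{p^\nu}$. So the first term
of the sum which can occur has $p^\nu=q_j$ and $i=j'$. Call its coefficient
$c_j$.

We claim that $c_j$ is a unit. The $p$-typical arcs of the reduction form
the Dieudonn\'e module $M$, a sum of eigenspaces $M_\chi$ of rank one, and
$M/\sV M$ is the Lie algebra. Thus $\sV M_{\chi^p}$ is $pM_\chi$ for
$\chi\in\Phi$ and is $M_\chi$ otherwise. As $\sV\sF=p$, the element
$\sF\gamma_j$ generates $M_{j^p}=\sV^{\nu-1}M_{j'}$, where $p^\nu=q_j$. It
is therefore not in $\sV^\nu M$, which proves the claim. If $q_j=p$
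throughout a cycle, then $\sF$ is bijective on the sum of the corresponding
eigenspaces. That would be a multiplicative part, so condition (i) holds.

Choose non-zero $\pi_j\in k$ with $c_j\pi_j^{q_j}=-p\pi_{j'}$. This is
possible with $\pi_j\in\mm$, since round a cycle these equations say that a
power of $\pi_j$ is a unit times a positive power of $p$. For
$\lambda_j(s)=\log\gamma_j(\pi_js)$, equation \eqref{eq:cartier} becomes
\[
\lambda_j(s)=s\epsilon_j+\frac1p\sum_{\nu,i}\lambda_i(b_{\nu ji}s^{p^\nu}),
\qquad b_{\nu ji}=c_{\nu ji}\pi_j^{p^\nu}/\pi_i.
\]
The first $b_{\nu ji}$ is $-p$. Iterating $|\pi_j|^{q_j}=|p\pi_{j'}|$ shows
that all later ones lie in $p\mm$. By induction on the degree, the
coefficients of the $\lambda_j$ are integral, and the congruence (ii)
follows.
\end{proof}

\begin{proposition}\label{prop:curve}
If $g\geq g_0(a)$, there is a stable curve $\mathcal C$ of compact type and
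genus $g$ over $\oo$, with smooth generic fibre, such that the formal group
of its Jacobian has a frame with at least $n$ special indices. We may choose
it so that the moduli point of the generic fibre lies on no proper closed
subvariety defined over $\overline{\mathbb Q}$.
\end{proposition}

\begin{proof}
We build the curve from pieces. Let $G_H$ be the Lubin--Tate group over $W$
for the unramified extension of $\mathbb Q_p$ of degree $H$. For $H\geq2$,
Lemma~\ref{lem:CM} applies to $G_H$ and its dual $G_H^\vee$, and the single
index of $G_H$ has $q_j=p^H$. By the Serre--Tate theorem \cite{Katz}, a
supersingular elliptic curve has a lift with formal group $G_2$. This gives
a piece of genus $1$ with a frame.

Suppose that $m=1$, so that $q=p^3$. There is a principally polarised
abelian threefold over $\Fbar$ with slopes $1/3$ and $2/3$, by the
Honda--Serre construction \cite{Tate} and an isogeny. The two isoclinic
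parts of its isocrystal are isotropic and dual to each other. Taking a
lattice in one and the dual lattice in the other, we may assume that its
polarised $p$-divisible group is the reduction of $G_3\times G_3^\vee$. By
the Serre--Tate theorem it lifts to a principally polarised abelian scheme
with formal group $G_3\times G_3^\vee$. Over $k$, every principally
polarised abelian threefold is a product of Jacobians \cite{OU}. Taking
stable models, we get a piece of compact type and genus $3$ with one
special index.

Suppose that $m>1$, and take the curve $y^p-y=x^n$. As a cyclic cover of
the $y$-line of degree $n$, it has good reduction over $W$ and genus
$(n-1)(p-1)/2=(q-p)/2$. Its reduction is an Artin--Schreier cover of the
$x$-line with one branch point, so has $p$-rank zero by the
Deuring--Shafarevich formula. The group $\mu_{q-1}$ acts by
$(x,y)\mapsto(\zeta x,\zeta^ny)$. For $0<i<n$ and $0<j<p$, the form
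$x^{-i}y^{j-1}dy$ has character $jn-i\in\ZZ/(q-1)$, is regular on the affine
curve and has order $ip-jn-1$ at infinity. These characters are distinct.
The involution $(i,j)\mapsto(n-i,p-j)$ changes the sign of both the character
and $ip-jn$. Hence the forms with $ip>jn$ are a basis of the regular forms,
and the characters on $H^1_{dR}$ are distinct. So Lemma~\ref{lem:CM} applies.
Multiplication by $-p$ takes the characters of the regular forms to the
integers $ip-jn$ in $[1,q-2]$. These are prime to $p$ and include $1$, for
$(i,j)=(q/p,p-1)$. Thus they meet the orbit $\{1,p,\dots,q/p\}$ exactly
once, and we have a special index.

In either case, join $n$ copies of the last piece and $g-g_0(a)$ elliptic
curves in a chain, along sections of their smooth loci. The Jacobian of the
resulting stable curve is the product of those of the pieces, so it has the
required frame.

Finally, this curve is given by a point $t^0\in\mm^{3g-3}$ of the universal
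deformation space $\operatorname{Spf}W[[t_1,\dots,t_{3g-3}]]$ of its special
fibre. Choose a formal group law for the Jacobian over this base. For
another point $t$, keep the same $\pi_j$ and the same power series
$\gamma_j$. The coefficients $c_i$ of $\log\gamma_j$ change by at most
$|t-t^0|$, and $|\pi_j^i/i|$ is bounded. So we still have a frame when $t$
is close to $t^0$. By Baire's theorem, such a $t$ can be chosen outside the
countably many proper analytic subsets coming from the boundary and from
subvarieties defined over $\overline{\mathbb Q}$.
\end{proof}

The generic fibre of $\mathcal C$ and any very general complex curve are
both obtained from the geometric generic curve of genus $g$ by extending
scalars. Hence some isomorphism of fields $\CC\cong\CC_p$ takes one to the
other. Our assertions are preserved by such an isomorphism, so we may now
take $C$ to be the generic fibre of $\mathcal C$. We fix the frame, with
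indices $1,\dots,g$ of which $1,\dots,n$ are special. Let $\pi$ be one of
the $\pi_j$ of largest norm, and fix $\varpi\in k$ with $|\pi|<|\varpi|<1$.

\section{Matrix coordinates}\label{sec:matrix}

We now describe bundles of rank $a$ by $g$-tuples of matrices. This will
give a finite list of functions in $K=k(\moduli{a}{\cO})$, and an embedding
of $K$ in $F$ for which their residues can be calculated.

Choose sections $P_1,\dots,P_g$ of the smooth locus of $\mathcal C$, with
distinct reductions, such that $\cO(\sum P_i)$ has no $H^1$ on the special
fibre. Choose an affine open set $\Spec R\subset\mathcal C$ containing them,
and $x\in R$ such that the values $c_i=x(P_i)$ are distinct modulo $\mm$ and
$x-c_i$ is a local parameter along $P_i$. Write $P_i(y)$ for the point with
$x=c_i+y$ in the residue disc of $P_i$. The vanishing of $H^1$ says that
$\delta_i(y)=[P_i(y)-P_i]$ is a basis of arcs in the formal Jacobian.

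We also choose finitely many $f_l\in R$ which vanish along all the $P_i$,
include $\prod(x-c_i)$, and together with $x$ generate the $\oo$-algebra
$R$. They generate the ideal of $\bigcup P_i$. A point of $\Spec R$ over a
valued extension of $k$ at which all $|f_l|<1$ is integral, and so lies in
the residue disc of some $P_i$. Conversely, $|f_l(P_i(y))|\leq|y|$.

Let $Q$ be the variety of quotients $\cO_C^a\to T$ of length $ga$ whose
kernel $E^\vee$ satisfies $\det E\cong\cO(a\sum P_i)$ and $H^1(E)=0$. It
contains the point with $E=\cO(\sum P_i)^a$. Since $h^0(E)=a$, a point of
$Q$ is a bundle with a basis of its sections, up to scalars. Thus $Q$ is
irreducible of dimension $g(N-1)$, and $k(Q)^{\PGL{a}}=K$.

Consider the open subset of $Q$ where $T$ is supported on $\Spec R$ and the
polynomials of degree less than $g$ in $k^a[x]$ map isomorphically onto $T$.
On it there are unique $a\times a$ matrices $z_1,\dots,z_g$ such that the
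columns of
\[
\Pi(x)=\prod_i(x-c_i)\cdot\Bigl(1-\sum_i\frac{z_i}{x-c_i}\Bigr)
\]
vanish in $T$. They transform by conjugation under $\PGL{a}$, and $\det\Pi$
is the characteristic polynomial of $x$ on $T$. The equations
\begin{equation}\label{eq:y}
y_i=z_i+\sum_{l\neq i}y_i(c_i-c_l+y_i)^{-1}z_l
\end{equation}
define $y_i=z_i+\cdots$ as power series over $\oo$ in the non-commuting
variables $z_1,\dots,z_g$. By the remainder theorem, \eqref{eq:y} says that
$x-c_i-y_i$ divides $\Pi(x)$ on the left.

The determinant of $E$ is naturally expressed through the arcs $\delta_i$,
whereas we understand the arcs $\gamma_j$. The next lemma passes from one to
the other without assuming that the matrices commute.

\begin{lemma}\label{lem:nc}
There are non-commutative polynomials $Z_1(z),\dots,Z_g(z)$ over $\oo$, with
no constant terms and with invertible linear part, such that
\begin{equation}\label{eq:diff}
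\sum_i\log\delta_i(y_i)-\sum_j\log\gamma_j(Z_j)
\end{equation}
is the sum of a finite linear combination of commutators and a series
$\mathcal R(z)$ with the following property. In the basis $\epsilon_j$, the
coefficients of $\mathcal R(\pi z)$ lie in $\mm$ and tend to zero.
\end{lemma}

\begin{proof}
Fix $\ell\geq2$. Let $\mathcal A$ be the free $\oo$-algebra on the $z_i$
modulo words of length $\ell$, and let $I$ be the ideal generated by the
$z_i$. For an arc $\gamma$ and $u\in I$, let $\langle\gamma,u\rangle$ be the
class of $(\log\gamma)(u)$ in
$\Lie\otimes\,\mathcal A_k/[\mathcal A_k,\mathcal A_k]$. Let $S_i$ be the
additive group generated by these classes with $u\in I^i$. Since
$\langle\gamma,u\rangle$ is additive in $\gamma$ and the $\gamma_j$ are a
basis, every element of $S_i$ is a sum of terms $\langle\gamma_j,v\rangle$
with $v\in I^i$.

Modulo commutators we have the necklace identity
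$(u+v)^i\equiv\sum_w|w|\,w^{i/|w|}$, where $w$ runs over the aperiodic cyclic
words in $u,v$ whose length $|w|$ divides $i$. Hence
\[
\langle\gamma,u+v\rangle=\sum_w\langle\sF_{|w|}\gamma,w\rangle.
\]
If $v\in I^i$, then every such word other than $u$ and $v$ lies in
$I^{i+1}$, and so
\[
\langle\gamma,u+v\rangle\equiv\langle\gamma,u\rangle+\langle\gamma,v\rangle
\pmod{S_{i+1}}.
\]
Therefore a solution of
$\sum\langle\delta_i,y_i\rangle\equiv\sum\langle\gamma_j,Z_j\rangle$ modulo
$S_i$ can be corrected to a solution modulo $S_{i+1}$. We start with $Z_j=0$
modulo $S_1$ and end at $S_\ell=0$. The linear part of $Z$ is the change of
basis between the tangent vectors of the two families of arcs, so it is
invertible.

The terms of \eqref{eq:diff} of degree less than $\ell$ are now combinations
of commutators. Let $\mathcal R$ be the rest. Its coefficients in degree $i$
have norm at most $i$ in the basis $e_j$, as the only denominators are
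integers not exceeding $i$. So it is enough to take $\ell$ so large that
$i|\pi|^i<\min|\pi_j|$ for all $i\geq\ell$.
\end{proof}

Put $s_0=1$ and $s_j=Z_j(z)/\pi_j$, and let $\tau$ be the reduced trace
divided by $a$. Let $\Omega$ be a complete valued extension of $k$. By a
\emph{small order} in a central simple $\Omega$-algebra of degree $a$, we
mean a subring $\Lambda$ which is the $\oo_\Omega$-span of a basis and
satisfies $\tau(\Lambda)\subset\oo_\Omega$. Suppose that $z_i\in
\mm_\Omega\Lambda$ and $s_j\in\Lambda$ for all $i,j$. Inverting the
substitution $Z$ shows that $z_i,y_i\in\pi\Lambda$. By Lemma~\ref{lem:nc}
and Definition~\ref{def:frame},
\begin{equation}\label{eq:theta}
\Theta:=\sum_i\tau(\log\delta_i(y_i))\equiv
\sum_j\bigl(\tau(s_{j'})-\tau(s_j^{q_j})\bigr)\epsilon_{j'}
\pmod{\mm_\Omega}.
\end{equation}
This is in fact a congruence between convergent power series over
$\oo_\Omega$ in the coordinates of the $s_j$. Define the divisor
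$D(y)=\sum_i\sum_\lambda P_i(\lambda)$, where $\lambda$ runs over the
eigenvalues of $y_i$ with multiplicity. Then $a\Theta$ is the logarithm of
the class of $D(y)-a\sum P_i$.

Let $U\subset Q$ be the open set on which the $z_i$ are defined and
$s_0,\dots,s_{N-1}$ is a basis of the matrix algebra. We shall see in
Proposition~\ref{prop:point} that it is not empty. Our list $\mathcal U$ of
invariant regular functions on $U$ consists of
\begin{enumerate}
\item[(a)] the $\tau(s_i)$ for $i<N$, and the coordinates in this basis of
the $s_is_l$ for $i,l<N$ and of all the $s_j$;
\item[(b)] the coordinates of the $z_i/\varpi$, and the non-leading
coefficients of the characteristic polynomials of the $f_l$ on $T$, divided
by $\varpi$.
\end{enumerate}

\begin{lemma}\label{lem:bounded}
Let $\Omega$ be algebraically closed, and take a point of $U(\Omega)$ at
which $|u|\leq1$ for all $u\in\mathcal U$. Then the $\oo_\Omega$-span
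$\Lambda$ of $s_0,\dots,s_{N-1}$ is a small order, and
\begin{enumerate}
\item[(i)] the functions in \textup{(b)} have norm less than $1$,
\item[(ii)] $\tau(s_{j'})\equiv\tau(s_j^{q_j})\pmod{\mm_\Omega}$ for all $j$,
\item[(iii)] there is an algebra homomorphism
$\varepsilon\colon\bar\Lambda\to\bar\Omega$ to the residue field of $\Omega$
with $s^a=\varepsilon(s)^a$ for all $s\in\bar\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bounds on (a) say that $\Lambda$ is a small order containing all the
$s_j$. The bounds on (b) give $z_i\in\varpi\Lambda$, and hence
$z_i,y_i\in\pi\Lambda$. They also show that $T$ is supported in the residue
discs of the $P_i$. The polynomials $\det(x-c_i-y_i)$ are coprime and divide
$\det\Pi$, so their product is $\det\Pi$. Thus the divisor of $T$ is $D(y)$.
At its points $|f_l|\leq|\pi|$, which completes the proof of (i). Also $D(y)$
is linearly equivalent to $a\sum P_i$. So $\Theta=0$, and (ii) follows from
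\eqref{eq:theta}.

For (iii), let $s\in\Lambda$. Its eigenvalues are integral. Let $\lambda$ be
one of them, and suppose that exactly $i$ of them are congruent to
$\lambda$. Choose a polynomial $P$ over $\oo_\Omega$ which is congruent to
$1$ at these and to $0$ at the others. The traces of $P(s)^{p^\nu}$ lie in
$a\oo_\Omega$ and tend to $i$. Since $a$ is a power of $p$ and
$1\leq i\leq a$, we get $i=a$. The Cayley--Hamilton theorem now gives
$\bar s^a=\bar\lambda^a$. So every element of $\bar\Lambda$ is a scalar plus
a nilpotent. Hence $\bar\Lambda$ is local, and we take $\varepsilon$ to be
its residue map.
\end{proof}

We turn to the generic point. Among the variables $t_i$ used to define $F$,
name $2m$ as $\alpha_1,\dots,\alpha_{2m}$. Let $A$ be the tensor product over
$F$ of the $m$ symbol algebras $(\alpha_{2i-1},\alpha_{2i})$ of degree $p$.
It has generators $\beta_l$, with $\beta_l^p=\alpha_l$, which commute up to
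$p$th roots of unity. The $N$ monomials $\mu$ in the $\beta_l$ with exponents
less than $p$ form a basis, and $\tau$ is the coefficient of $1$. So they span
a small order $\Lambda_0$. Its reduction is the field
\[
B=\kappa(\alpha_1^{1/p},\dots,\alpha_{2m}^{1/p}),
\]
of degree $N$ over $\kappa$, and we again write $\tau\colon B\to\kappa$ for
the induced linear form. Name $g(N-1)$ further variables as $t_{j\mu}$, for
$1\leq j\leq g$ and $\mu\neq1$.

\begin{proposition}\label{prop:point}
There are elements $s_j=v_j+\sum_{\mu\neq1}t_{j\mu}\mu$ of $\Lambda_0$, with
$v_j\in\oo_F$, which after splitting $A$ are the coordinates $s_j$ of a
generic point of $U$. This point induces an embedding $\eta\colon K\to F$
with $|\eta(u)|\leq1$ for all $u\in\mathcal U$.
\end{proposition}

\begin{proof}
For any $v_j\in\oo_F$, define $z_i\in\pi\Lambda_0$ by inverting
$Z_j(z)=\pi_js_j$, and define $y_i$ by \eqref{eq:y}. By \eqref{eq:theta}, the
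system $\Theta=0$ in the unknowns $v_j$ reduces to
$\bar v_{j'}=\bar s_j^{\,q_j}$. The right side is $\bar v_j^{\,q_j}$ plus an
element of $\kappa$. So the reduced system is finite \'etale, and has a
solution in the separably closed field $\kappa$. Hensel's lemma gives
$v_j\in\oo_F$ with $\Theta=0$.

Let $\Omega$ be the completed algebraic closure of $F$. Identify $A_\Omega$
with the matrix algebra, by a splitting defined over a finite Galois extension
of $k(\alpha_1,\dots,\alpha_{2m})$. Let $T_i$ be $\Omega^a$, with $R$ acting
by its expansion at $P_i$ evaluated at $y_i$, and consider the diagonal
surjection $\cO^a\to T=\bigoplus T_i$. Choose an $\oo_\Omega$-lattice in
$\Omega^a$ stable under $\Lambda_0$. The $y_i$ vanish on its reduction, so our
quotient specialises to $\cO^a\to\bigoplus\cO_{P_i}^a$ on the special fibre.
By semicontinuity, $H^1(E)=0$ and the polynomials of degree less than $g$ map
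isomorphically onto $T$. Equation \eqref{eq:y} shows that the matrices attached
to this quotient are the given $z_i$.

We must check the determinant. The class $c$ of $D(y)-a\sum P_i$ has logarithm
zero, and we have to exclude torsion. Replace every $s_j$ by $\lambda s_j$,
with $|\lambda|\leq1$. The coordinates of the resulting class $c(\lambda)$ are
integral power series in the coefficients of the characteristic polynomials of
the $y_i$. So they are convergent power series in $\lambda$ on the closed unit
disc, and $c(0)=0$. By \eqref{eq:theta}, $\log c(\lambda)=a\Theta$ has norm at
most $|a\pi|<|p|$ in the basis $e_j$. Hence $\exp\log c(\lambda)$ is also given
by convergent power series on that disc. It equals $c(\lambda)$ for small
$\lambda$, and therefore for $\lambda=1$. Thus $c=0$, and we have a point
of $Q$.

The matrix $(\bar t_{j\mu})$ with $1\leq j<N$ is invertible, so
$s_0,\dots,s_{N-1}$ is a basis of $\Lambda_0$. The point therefore lies in $U$,
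and the bounds on $\mathcal U$ hold. The $t_{j\mu}$ are linear combinations of
the entries of the $s_j$, with coefficients algebraic over $k(\alpha)$. They
are algebraically independent over $k(\alpha)$ and their number is $\dim Q$, so
the point is generic. Finally, it is defined over a finite Galois extension of
$F$. By the Skolem--Noether theorem, the Galois group acts on $(y_i)$ by
simultaneous conjugation. So invariant functions take their values in $F$.
\end{proof}

Write $w_j\in B$ for the residues of these $s_j$, and
$w_j=\sum_{i<N}b_{ji}w_i$. Let $\kappa_1\subset\kappa$ be the field generated
over $\Fbar$ by the residues of the $\eta(u)$ for $u\in\mathcal U$.

\begin{lemma}\label{lem:generic}
\begin{enumerate}
\item[(i)] Derivations of $\kappa$ take arbitrary values on the elements
$b_{ji}$ with $j\geq N$ and $1\leq i<N$.
\item[(ii)] $\trdeg(\kappa_1/\Fbar)\geq(N-1)(g+1-2m)$.
\end{enumerate}
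\end{lemma}

\begin{proof}
For $j\geq N$ we have $\bar t_{j\mu}=\sum_{i\geq1}b_{ji}\bar t_{i\mu}$. So the
$b_{ji}$ in (i) can replace these $\bar t_{j\mu}$ as independent generators of
$\Fbar(t_1,t_2,\dots)$. Since $\kappa$ is separable algebraic over this field,
(i) follows.

For (ii), write $\bar\beta_l=\sum_{i<N}x_{li}w_i$ and put
$\kappa_2=\kappa_1(x_{li})$. Then $\bigoplus_{i<N}\kappa_2w_i$ is a subring of
$B$ containing all the monomials and all the $w_j$. So $\kappa_2$ contains the
$\bar\alpha_l$ and $\bar t_{j\mu}$, and has transcendence degree at least
$2m+g(N-1)$.

The $2mN$ elements $x_{li}$ satisfy the $N-1$ equations $\tau(\mu)=0$, for
$\mu\neq1$, which are polynomial equations over $\kappa_1$. Given a monomial
$\nu\neq1$, choose a $\beta_l$ which occurs in it, and vary $\bar\beta_l$ in the
direction $\bar\beta_l\nu^{-1}$. The derivative of $\tau(\mu)$ is
$\tau(\mu\nu^{-1})$ times the exponent of $\beta_l$ in $\mu$. This is non-zero
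exactly when $\mu=\nu$. So the Jacobian matrix of the equations has rank $N-1$,
and $\trdeg(\kappa_2/\kappa_1)\leq2mN-(N-1)$. Subtracting gives (ii).
\end{proof}

\section{Rigidity of the generic point}\label{sec:rigid}

We can now show that a rational curve through $\eta$ does not change the
residues of the functions in $\mathcal U$. This gives the following bound, from
which the remaining theorems of the introduction will follow. Two lemmas in
characteristic $p$ are needed, and are proved at the end.

\begin{theorem}\label{thm:main}
For the curve $C$ of Section~\ref{sec:curve},
\[
e(\moduli{a}{\cO})\geq(a^2-1)(g+1-2m).
\]
\end{theorem}

\begin{proof}
We first prove the following claim. Let $\phi\colon K\to F(t)$ be a
$k$-embedding such that, for every $u\in\mathcal U$, the Gauss norm of $\phi(u)$
is at most $1$, and its reduction in $\kappa(t)$ is regular at $t=0$ with value
$\overline{\eta(u)}$. Then all these reductions are constant.

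Let $\Omega$ be the completed algebraic closure of $F(t)$ for the Gauss norm.
Lift $\phi$ to a point of $U(\Omega)$ and apply Lemma~\ref{lem:bounded}. The
functions in (b) reduce to zero, so only those in (a) concern us. Let
$B'\subset\bar\Lambda$ be the $\kappa(t)$-span of $\bar s_0,\dots,\bar s_{N-1}$.
It is a subring which contains all the $\bar s_j$ and on which $\tau$ takes
values in $\kappa(t)$. Put $\sigma_j=\varepsilon(\bar s_j)$. Then $\sigma_j^a$
is the coordinate of $\bar s_j^{\,a}$ along $1$, which is a polynomial in the
reductions of the functions in (a). Hence $\sigma_j^a$ lies in $\kappa(t)$ and
is regular at $0$, with value $w_j^a$.

The elements $\sigma_0,\dots,\sigma_{N-1}$ are linearly independent over
$\kappa(t)$. Indeed, a relation could be scaled to be regular and non-zero at
$0$. Raising it to the power $a$ and setting $t=0$ would give a relation between
$w_0,\dots,w_{N-1}$. So $\varepsilon$ embeds $B'$ in $\kappa(t)^{1/a}$, and we
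identify $B'$ with its image.

As $a$ divides $q$, the element $\sigma_j^q$ lies in $\kappa(t)$. Since the
indices $1,\dots,n$ are special and $\tau(1)=1$, Lemma~\ref{lem:bounded}(ii)
gives
\[
\tau(\sigma_j)=\sigma_j^q\qquad(0\leq j\leq n).
\]
By Lemma~\ref{lem:generic}(i), we may apply Lemma~\ref{lem:bundle} below. It
shows that $\sigma_j^a$ is constant, so that $\sigma_j=w_j$, for $j\leq n$.
These elements include a basis of $B'$. Thus $B'=B(t)$, and $\tau$ is the linear
extension of the original form on $B$, because $\tau(w_i)=w_i^q$ holds for both
when $i<N$. Now $B(t)^p\subset\kappa(t)$, and Lemma~\ref{lem:bounded}(ii) reads
\[
\tau(\sigma_{j'})=\sigma_j^{q_j}\qquad(1\leq j\leq g).
\]
By Lemma~\ref{lem:wound} below, every $\sigma_j$ lies in $B$. So the functions
in (a) have constant reductions, and the claim is proved.

Now take a dense open subset of $\moduli{a}{\cO}$ on which all $u\in\mathcal U$
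are regular, and a map $f$ to it with $f(0)=\eta$, as in
Definition~\ref{def:e}. Since $\eta$ is generic, $f$ gives an embedding
$\phi\colon K\to F(t)$. For $\rho>0$, let $|\cdot|_\rho$ be the Gauss norm with
$|t|_\rho=\rho$. For each non-zero rational function, this is a continuous
function of $\rho$ which is piecewise of the form $c\rho^i$, with $c\in|F^*|$ and
$i\in\ZZ$. Consider
\[
M(\rho)=\max_{u\in\mathcal U}|\phi(u)-\eta(u)|_\rho,
\]
which tends to $0$ as $\rho\to0$.

Suppose that $M$ takes the value $1$, and let $\rho$ be the first radius where it
does. The exponent $i$ just to the left of $\rho$ is positive, so $\rho\in|F^*|$,
and after rescaling $t$ we may assume that $\rho=1$. If a rational function has
Gauss norm $1$, then the order of its reduction at $t=0$ is its exponent $i$ just
to the left of $\rho=1$. Hence the reductions of all the $\phi(u)-\eta(u)$ vanish
at $t=0$, and at least one of them is not zero. This contradicts the claim.

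So $M(\rho)<1$ for all $\rho$. Taking $\rho$ large, we find that $u(f(\infty))$
and $\eta(u)$ have the same residue. Thus the field of the point under
$f(\infty)$ contains elements whose residues generate $\kappa_1$. Elements whose
residues are algebraically independent over $\Fbar$ are algebraically independent
over $k$. The theorem now follows from Lemma~\ref{lem:generic}(ii).
\end{proof}

We deduce Theorem~\ref{thm:2}. By \eqref{eq:KS} and Lemma~\ref{lem:e},
\[
\sdim\moduli{r}{L}\geq e(\moduli{h}{\cO})=e(\moduli{a}{\cO}),
\]
which gives the first inequality. Suppose that $\moduli{r}{d}$ is stably
birational to $Y$. Rational maps from affine space to an abelian variety are
constant, so the determinant induces a dominant rational map from $Y$ to the
Jacobian. Its general fibre is stably birational to some $\moduli{r}{L}$, which
gives the second inequality. For $h=p$, the two bounds are the dimensions of
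$\moduli{p}{\cO}$ and $\moduli{p}{0}$.

In Theorem~\ref{thm:1}, the sufficiency of the conditions is \eqref{eq:KS}, and
the dimension determines $r$. So we need only show that the stable birational
type determines $h$. The fibres of the determinant are unirational. Hence a stable
birational equivalence between $\moduli{r}{d}$ and $\moduli{r'}{d'}$ respects
these fibres, and it is enough to treat fixed determinants. If $h\neq h'$, we may
assume that for some prime $p$ the largest powers $a=p^m$ and $a'$ of $p$ dividing
$h$ and $h'$ satisfy $a>a'$. Since $g\geq a^5\geq g_0(a)$, Lemma~\ref{lem:e} and
Theorem~\ref{thm:main} give
\[
e(\moduli{h'}{\cO})\leq(a'^2-1)(g-1)<\tfrac14(a^2-1)(g-1)
<(a^2-1)(g+1-2m)\leq e(\moduli{h}{\cO}).
\]
So the two spaces are not stably birational.

It remains to prove the two lemmas. The first is where the large number of special
indices is used. Derivations of $\kappa$ produce many sections of a vector bundle
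on $\PP^1$, whose degree is negative unless the family is constant.

\begin{lemma}\label{lem:bundle}
Let $\sigma_0=1,\sigma_1,\dots,\sigma_n\in\kappa(t)^{1/a}$ span a
$\kappa(t)$-vector space with basis $\sigma_0,\dots,\sigma_{N-1}$, and write
$\sigma_j=\sum_{i<N}b_{ji}(t)\sigma_i$. Suppose that
\begin{enumerate}
\item[(i)] all $\sigma_j^a$ and $b_{ji}(t)$ are regular at $t=0$,
\item[(ii)] derivations of $\kappa$ take arbitrary values on the $b_{ji}(0)$ with
$N\leq j\leq n$ and $1\leq i<N$,
\item[(iii)] there is a linear form $\tau$ on this space with
$\tau(\sigma_j)=\sigma_j^q$ for all $j$.
\end{enumerate}
Then $\sigma_j^a\in\kappa$ for all $j$.
\end{lemma}

\begin{proof}
On $\PP^1_\kappa$, let $\cE=\sum\cO\sigma_j$ and $\cL=\sum\cO\sigma_j^a$. These
are a vector bundle of rank $N$ and a line bundle containing $\cO$. We must show
that $d=\deg\cL$ is zero. The $a$th power of a local section of $\cE$ lies in
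$\cL$, so every line subbundle of $\cE$ has degree at most $d/a$. As $\cE$ is a
sum of line bundles,
\[
\deg\cE\leq Nd/a.
\]
The image of $\cE$ under $\tau$ is $\sum\cO\sigma_j^q=\cL^{q/a}$. Define $\cK$ and
$\cE_0$ by the exact sequences
\[
0\to\cK\to\cO^{n+1}\to\cE\to0,\qquad
0\to\cE_0\to\cE\xrightarrow{\ \tau\ }\cL^{q/a}\to0.
\]

Extend a derivation $\partial$ of $\kappa$ to $\cO_{\PP^1}$ by $\partial t=0$. The
rule $(x_j)\mapsto\sum\partial(x_j)\sigma_j$ defines an $\cO$-linear map
$\cK\to\cE$. We check that its image lies in $\cE_0$. If $\sum x_j\sigma_j=0$, then
applying $\tau$ gives $\sum x_j\sigma_j^q=0$. Each $\sigma_j^q=(\sigma_j^a)^{pa}$ is
a $p$th power in $\kappa(t)$, so $\sum\partial(x_j)\sigma_j^q=0$, as required.

Near $t=0$, the bundle $\cK$ has a basis given by the relations
$\sigma_j-\sum b_{ji}\sigma_i=0$ for $j\geq N$, and $\cE_0$ has the basis
$\sigma_i-\sigma_i^q\sigma_0$ for $1\leq i<N$. In these bases our map has matrix
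$(-\partial b_{ji})$. By (ii), the global sections of $\cK^\vee\otimes\cE_0$ span
its fibre at $0$, so its degree is non-negative. On the other hand,
\begin{align*}
\deg(\cK^\vee\otimes\cE_0)
&=(n+1-N)(\deg\cE-qd/a)+(N-1)\deg\cE\\
&\leq\bigl(n-p(n+1-N)\bigr)Nd/a\\
&=(1-p)Nd/a,
\end{align*}
using $q=pN$ and $n(p-1)=q-1$. Therefore $d=0$ and $\cL=\cO$.
\end{proof}

The second lemma says that a certain unipotent group contains no rational curves.
It is a comparison of pole orders, of a kind familiar from the theory of wound
unipotent groups (cf.\ \cite{Oes}).

\begin{lemma}\label{lem:wound}
Let $\sigma_1,\dots,\sigma_g\in B(t)$ satisfy $\tau(\sigma_{j'})=\sigma_j^{q_j}$ for
all $j$, where $\tau\colon B(t)\to\kappa(t)$ is the linear extension of the form on
$B$. Then every $\sigma_j$ lies in $B$.
\end{lemma}

\begin{proof}
Let $P$ be a closed point of $\PP^1_\kappa$, with normalised valuation $v$. Since
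$B^p\subset\kappa$, this valuation extends uniquely to $B(t)$, with values in
$\frac1p\ZZ$. The valuation ring of the extension is $B\otimes_\kappa\cO_P$, and
$\tau$ maps it into $\cO_P$. So if $d_j=\max(0,-v(\sigma_j))$, then
$\tau(\sigma_{j'})$ has a pole of order at most $\lceil d_{j'}\rceil$. Hence
\[
q_jd_j\leq\lceil d_{j'}\rceil\leq p\,d_{j'}.
\]
All $q_j$ are at least $p$, and every cycle contains one which is larger. Going round
the cycles gives $d_j=0$ for all $j$. Thus the $\sigma_j$ have no poles on $\PP^1_B$,
and are constant.
\end{proof}

\end{document}
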